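\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\title[The normality of the reciprocal Fibonacci constant]{The normality of the reciprocal Fibonacci constant in the golden ratio base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F_n$ be the $n$th Fibonacci number and let $\psi=\sum_{n\geq 1}1/F_n$. It is known that the expansion of $\psi$ in the golden ratio base is not eventually periodic. We prove that it is normal. The proof also shows that $\sum_{n\geq 1}1/(\beta^n-1)$ is normal in base $\beta$ for every irrational Pisot number $\beta$.
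\end{abstract}

\maketitle

\section{Introduction}

Let $\beta>1$. Every positive real number has a greedy expansion in base $\beta$, whose digits are generated by the map $t\mapsto\{\beta t\}$. This map preserves a unique absolutely continuous probability measure, the Parry measure \cite{Par1960}. A number is \emph{normal in base $\beta$} if every finite word occurs in its expansion with the frequency prescribed by that measure. For integer $\beta$ this is Borel's notion of normality.

Almost every number is normal, and it is an old problem to prove normality, in any base, for a classical constant (see \cite{BB2013,BC2002}). The familiar normal numbers were built for the purpose. In integer bases they include the concatenation of Champernowne \cite{Cha1933} and the sparse series of Stoneham and of Bailey and Crandall \cite{BC2002}. In non-integer bases there are concatenations due to Ito and Shiokawa \cite{IS1975}, Bertrand-Mathis and Volkmann \cite{BV1989}, and Scheerer \cite{Sch2015}.

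We consider the reciprocal Fibonacci constant
\[
\psi:=\sum_{n\geq 1}\frac{1}{F_n},\qquad F_1=F_2=1,\quad F_{n+2}=F_{n+1}+F_n,
\]
in the base $\phi=(1+\sqrt5)/2$. Andr\'e-Jeannin \cite{AJ1989} proved that $\psi$ is irrational, and Bundschuh and V\"a\"an\"anen \cite{BV1994} that $\psi\notin\Q(\sqrt5)$. Hence the expansion of $\psi$ in base $\phi$ is not eventually periodic. We know of no earlier result on the frequency of any digit in this expansion. We determine the frequencies of all words.

\begin{theorem}\label{thm:fib}
The number
\[
\psi=\sum_{n\geq1}\frac1{F_n}=3.35988\ldots
\]
is normal in base $\phi$. Moreover, the sequence $(F_m\psi)_{m\geq1}$ is uniformly distributed modulo one.
\end{theorem}

For example, the digit $1$ has frequency $(5-\sqrt5)/10$. The base is essential to our method, which gives no information about the decimal digits of $\psi$.

Theorem \ref{thm:fib} is a case of a result about power series whose coefficients resemble the divisor function $\tau$. Let $a\geq2$ be an integer, and let $\omega(n)$ be the number of distinct prime factors of $n$. We say that $f:\mathbb N\to\Z$ is of \emph{divisor type $a$} if $|f(n)|\ll\tau(n)^{O(1)}$ and there are positive integers $c$ and $M$ with the following two properties.
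\begin{itemize}
\item[(D1)] If $r$ is squarefree and $(r,mM)=1$, then $f(mr)$ depends only on $m$ and on the number of prime factors of $r$ in each reduced class modulo $M$.
\item[(D2)] We have $f(c)\neq0$, and $f(cr)=f(c)a^{\omega(r)}$ for all squarefree $r$ with $(r,cM)=1$.
\end{itemize}
Such a function need not be multiplicative, and the one attached to $\psi$ is not. Recall that a Pisot number is a real algebraic integer greater than one whose other conjugates lie in the open unit disc.

\begin{theorem}\label{thm:general}
Let $f$ be of divisor type $a$, and let $\beta$ be a Pisot number for which $\log a/\log\beta$ is irrational. Put $\xi=\sum_{n\geq1}f(n)\beta^{-n}$.
\begin{itemize}
\item[(i)] For every non-zero $\gamma\in\Z[\beta]$, the sequence $(\gamma\xi\beta^m)_{m\geq1}$ is uniformly distributed modulo one.
\item[(ii)] Every positive number of the form $\gamma\xi$ with $\gamma\in\Q(\beta)$ is normal in base $\beta$.
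\end{itemize}
\end{theorem}

The condition on $\log a/\log\beta$ holds automatically when $\beta$ is irrational, since a relation $\beta^i=a^j$ would give all conjugates of $\beta$ the same modulus. Taking $f=\tau$ shows that the Lambert series
\begin{equation}\label{eq:lambert}
\sum_{n\geq1}\frac1{\beta^n-1}=\sum_{n\geq1}\frac{\tau(n)}{\beta^n}
\end{equation}
is normal in base $\beta$ for every irrational Pisot number $\beta$. The theorem also allows $\beta$ in \eqref{eq:lambert} to be any integer other than a power of two. Some restriction is needed here. Indeed, $\tau(n)$ is a power of two times the value of $\tau$ at the squarefull part of $n$, and this value has bounded mean. So for $\beta=2^j$ the first $jN$ binary digits of \eqref{eq:lambert} include only $O(N)$ ones, which rules out normality for large $j$.

The closest earlier work on digits concerns integer bases. Erd\H{o}s \cite{Erd1948} proved that \eqref{eq:lambert} is irrational for integer $\beta$ by finding long runs of zeros in its expansion. Bailey and Crandall \cite{BC2002} studied whether it is normal for $\beta=2$, and Campbell \cite{Cam2026} recently showed that the word $11$ occurs infinitely often in that case. Erd\H{o}s and Campbell use congruences to make coefficients divisible by powers of the base. This controls a sparse set of positions, and it has no counterpart when the base is a unit such as $\phi$. We use the leading digits of the coefficients instead.

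The main difficulty is that one digit of $\psi$ near position $x$ depends on the full factorizations of about $\log\log x$ consecutive integers. We deal with their large prime factors by comparing many dilated intervals. Dilations were applied to the tails of a Lambert series by Tao and Ter\"av\"ainen \cite{TT2025}, who proved that $\sum\omega(n)2^{-n}$ is irrational. The idea of combining dilations with an entropy bound and a large deviation inequality comes from Tao's work on the logarithmic Chowla conjecture \cite{Tao2016}; see \cite{OAI2026} for two-point correlations with ordinary averages. Our entropy bound is supplied by the multiplication table theorem, and we need no estimate for correlations of multiplicative functions.

Section \ref{sec:notation} fixes the parameters and lists the standard results we quote. Section \ref{sec:outline} deduces both theorems from five propositions and proves the first of them. The other four occupy one section each.

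\section{Notation and background}\label{sec:notation}

We fix $f,a,c,M,\beta$ as in Theorem \ref{thm:general}, a non-zero $\gamma\in\Z[\beta]$, and $\epsilon\in(0,1)$. Constants may depend on all of these. The integer $x$ tends to infinity, and $o(\cdot)$ refers to this limit. We put $\kappa=\log a/\log\beta$ and
\begin{gather*}
L=\log\log x,\qquad \lambda=\log L,\qquad \ell=\lfloor L^3\rfloor,\qquad P=\lfloor\exp(\lambda^{1/10})\rfloor,\qquad s=\lfloor\lambda^{3/4}\rfloor,\\
k=2P\ell,\qquad z=k^3,\qquad y=x^{1/k^2},\qquad W=\prod_{p\leq z}p^z,\\
I=\{Z\in\Z:|Z-L|\leq\lambda\sqrt L\}.
\end{gather*}
The letter $p$ always denotes a prime. Note that $P$ and $e^s$ are $L^{o(1)}$, and that $W=x^{o(1)}$. Mertens' theorem gives
\[
\mu:=\sum_{z<p\leq y}\frac1p=L+O(\lambda).
\]
As usual $e(t)=e^{2\pi it}$, the fractional part of $t$ is $\{t\}$, and $\|t\|$ is the distance from $t$ to $\Z$.

We use three elementary facts about prime factors. By the linear sieve \cite{FI2010}, any interval of length $H\geq(2P)^{10}$ contains
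\begin{equation}\label{eq:sieve}
\asymp H/\log P
\end{equation}
integers with no prime factor $\leq2P$. Next, $\sum_{n\leq2x}t^{\omega(n)}\ll x(\log x)^{t-1}$ uniformly for $1/2\leq t\leq2$. Choosing $t=1\pm\lambda/\sqrt L$ gives
\begin{equation}\label{eq:HR}
\#\{n\leq2x:\omega(n)\notin I\}\ll xe^{-\lambda^2/3}=o(x/\ell).
\end{equation}
Finally, let $\omega^\flat(n)$ count the prime factors of $n$ in $(z,y]$. The other primes up to $2x$ have reciprocal sum $L-\mu+O(1)\ll\lambda$, so the Tur\'an--Kubilius inequality gives
\begin{equation}\label{eq:TK}
\sum_{n\leq2x}\big(\omega(n)-\omega^\flat(n)-(L-\mu)\big)^2\ll x\lambda.
\end{equation}
See \cite[Chapter III.3]{Ten2015} for the last two facts.

The following form of the multiplication table theorem goes back to Erd\H{o}s \cite{Erd1960}. It is weaker than the sharp estimate of Ford \cite{For2008}, in which the exponent is $0.086\ldots$.

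\begin{lemma}[Integers with a divisor in a dyadic interval]\label{lem:table}
For $H\geq P^2$, the number of $n\leq H$ with a divisor in $(P,2P]$ is $\ll H(\log P)^{-1/12}$.
\end{lemma}

Since $\kappa$ is an irrational quotient of logarithms of algebraic numbers, Baker's theorem \cite[Theorem 3.1]{Bak1975} gives $\|q\kappa\|\gg q^{-O(1)}$ for integers $q\geq1$. The points $\{\kappa Z\}$, $Z\in I$, therefore have discrepancy at most a fixed negative power of $|I|$ \cite[Chapter 2, Theorem 3.2]{KN1974}. Koksma's inequality \cite[Chapter 2, Theorem 5.1]{KN1974} turns this into the next lemma.

\begin{lemma}[Distribution of leading digits]\label{lem:baker}
There is a constant $c_0>0$ such that every $G\in C^1[0,1]$ satisfies
\[
\frac1{|I|}\sum_{Z\in I}G(\{\kappa Z\})=\int_0^1G(t)\,dt+O\big(L^{-c_0}\max|G'|\big).
\]
\end{lemma}

We also need two results from ergodic theory. The $\beta$-shift $\Sigma$ is the set of two-sided sequences all of whose finite words occur in greedy expansions in base $\beta$. It has topological entropy $\log\beta$, and the Parry measure gives its only invariant measure of that entropy \cite{Hof1978}. A surjective endomorphism of a torus, with eigenvalues $\beta_i$, has entropy $\sum_i\log\max(1,|\beta_i|)$ with respect to Haar measure \cite[Chapter 8]{Wal1982}.

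\section{Outline of the proof}\label{sec:outline}

The first step uses the Pisot property to express $\gamma\xi\beta^m$ modulo one through the values of $f$ near $m$. With $\Tr$ the trace from $\Q(\beta)$ to $\Q$, define
\[
w_j=\begin{cases}\gamma\beta^{-j},&j\geq1,\\ \gamma\beta^{-j}-\Tr(\gamma\beta^{-j}),&j\leq0.\end{cases}
\]
Then $|w_j|\ll\theta^{|j|}$ for some $\theta\in(0,1)$. A \emph{block} is a set $J(b)=\{b+1,\ldots,b+\ell\}$, and for a block $J$ we put
\[
S(J)=\sum_{m\in J}e\Big(\sum_{n\in J}f(n)w_{n-m}\Big).
\]

\begin{proposition}[Reduction to blocks]\label{prop:blocks}
We have
\[
\Big|\sum_{m\leq x}e(\gamma\xi\beta^m)\Big|\leq\frac1\ell\sum_{1\leq b\leq x}|S(J(b))|+o(x).
\]
\end{proposition}

\begin{proof}
Set $f(n)=0$ for $n\leq0$. The traces above are integers, so $\gamma\xi\beta^m$ is congruent modulo one to $T(m)=\sum_{j\in\Z}f(m+j)w_j$. Hence
\[
\sum_{m\leq x}e(\gamma\xi\beta^m)=\frac1\ell\sum_{i=1}^\ell\sum_{1\leq b\leq x}e(T(b+i))+O(\ell).
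\]
We remove from $T(b+i)$ the terms with $i+j\notin[1,\ell]$. The values of $i$ within $\sqrt\ell$ of an end of $[1,\ell]$ contribute $O(x/\sqrt\ell)$ before and after this change. For any other $i$ the removed terms have $|j|\geq\sqrt\ell$. Since $\sum_{n\leq H}|f(n)|\ll H(\log H)^{O(1)}$, the sum over $b$ changes by
\[
\ll\sum_{|j|\geq\sqrt\ell}\theta^{|j|}\sum_{n\leq2x+|j|}|f(n)|\ll xe^{O(L)}\sum_{j\geq\sqrt\ell}j^2\theta^j=o(x).\qedhere
\]
\end{proof}

The cancellation in $S(J)$ will come from a thin set of terms. Call $n$ \emph{marked} if $n=cr$, where $r$ is squarefree and has no prime factor $\leq2P$. For marked $n$ we write
\[
Z(n)=\omega(n/c),\qquad t(n)=n-\lfloor\kappa Z(n)\rfloor.
\]
By (D2), the $n$th term of $\xi$ is then $f(c)\beta^{\{\kappa Z(n)\}}\beta^{-t(n)}$. Its expansion starts near position $t(n)$, and its leading digits are governed by $\{\kappa Z(n)\}$. Lemma \ref{lem:baker} lets us control $s$ of these digits, so we want most positions to lie within distance $s$ after some $t(n)$. We call a block $J$ \emph{regular} if
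\begin{itemize}
\item[(R1)] $J$ contains at most $\ell\lambda^{-1/20}$ marked integers,
\item[(R2)] $Z(n)\in I$ for each marked $n\in J$,
\item[(R3)] for all but at most $\epsilon\ell$ of the $m\in J$ there is a marked $n\in J$ with $m-s<t(n)\leq m$.
\end{itemize}

\begin{proposition}[Most blocks are regular]\label{prop:regular}
The block $J(b)$ is regular for all but $o(x)$ integers $1\leq b\leq x$.
\end{proposition}

Call a block \emph{bad} if it is regular and $|S(J)|>3\epsilon\ell$. The next proposition says that only an exponentially small proportion of the conceivable values of the $Z(n)$ make a block bad. The function $B$ stands for the contribution of the unmarked integers, about which nothing is assumed.

\begin{proposition}[Few choices of exponents are bad]\label{prop:count}
There is a constant $\eta>0$ such that the following holds for large $x$. Let $\mathcal R\subseteq\{1,\ldots,\ell\}$ have $R\leq\ell\lambda^{-1/20}$ elements, and let $B:\{1,\ldots,\ell\}\to\R$ be arbitrary. Then at most $|I|^Re^{-\eta\ell}$ vectors $(Z_n)\in I^{\mathcal R}$ have both of these properties:
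\begin{itemize}
\item for all but at most $\epsilon\ell$ integers $m\in[1,\ell]$ there is $n\in\mathcal R$ with $m-s<n-\lfloor\kappa Z_n\rfloor\leq m$;
\item we have
\[
\Big|\sum_{m=1}^\ell e\Big(B(m)+f(c)\sum_{n\in\mathcal R}a^{Z_n}w_{n-m}\Big)\Big|>3\epsilon\ell.
\]
\end{itemize}
\end{proposition}

This would finish the proof if the factorizations of the integers in a block were independent. The primes in $(z,y]$ do behave independently, but we cannot describe the joint behaviour of the primes above $y$. We also cannot sum over all possibilities for them, since one block allows far more than $e^{\eta\ell}$.

We therefore study many blocks together. Given $N$, we take the block just above $N/d$ for each of $\asymp P$ integers $d$ of size about $P$. An element $n$ of the $d$th block has the same large prime factors as $dn$, and all the products $dn$ lie in $(N,N+k]$. By Lemma \ref{lem:table} they usually take only $o(k)$ distinct values. It follows that the relevant information about large primes, for all the blocks at once, has only $e^{o(k)}$ possible values. The products coming from marked integers are never shared between blocks. So the savings $e^{-\eta\ell}$ multiply, and together they outweigh the factor $e^{o(k)}$.

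\begin{proposition}[Few blocks are bad]\label{prop:bad}
The block $J(b)$ is bad for only $o(x)$ integers $1\leq b\leq x$.
\end{proposition}

The last proposition passes from uniform distribution to digits. Its proof is a standard entropy argument. The connection between the two notions in Pisot bases was developed by Bertrand-Mathis \cite{BM1986}.

\begin{proposition}[Uniform distribution implies normality]\label{prop:normal}
If a real number $\xi$ satisfies conclusion \textup{(i)} of Theorem \ref{thm:general}, then it satisfies conclusion \textup{(ii)}.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:general} assuming Propositions \ref{prop:regular}--\ref{prop:normal}]
By Propositions \ref{prop:regular} and \ref{prop:bad}, we have $|S(J(b))|\leq3\epsilon\ell$ for all but $o(x)$ integers $b\leq x$. Proposition \ref{prop:blocks} then gives
\[
\Big|\sum_{m\leq x}e(\gamma\xi\beta^m)\Big|\leq3\epsilon x+o(x).
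\]
Here $\epsilon$ is arbitrary, and $\gamma$ may be replaced by any non-zero integer multiple. Weyl's criterion gives (i), and Proposition \ref{prop:normal} gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fib}]
Binet's formula yields
\[
\frac1{F_m}=\frac{\sqrt5\,\phi^{-m}}{1-(-1)^m\phi^{-2m}}=\sqrt5\sum_{j\geq0}(-1)^{jm}\phi^{-(2j+1)m}.
\]
Let $\chi$ be the non-principal character modulo $4$. Collecting terms, we obtain $\psi=\sqrt5\,\xi$, where $\xi=\sum_nf(n)\phi^{-n}$ and
\[
f(n)=\begin{cases}\sum_{d\mid n}\chi(d),&n\text{ odd},\\ \#\{d\mid n:d\text{ odd}\},&n\text{ even}.\end{cases}
\]
Clearly $|f|\leq\tau$. If $r$ is squarefree and $(r,4m)=1$, then $f(mr)$ equals $f(m)2^{\omega(r)}$ for even $m$, and $f(m)\prod_{p\mid r}(1+\chi(p))$ for odd $m$. Thus $f$ is of divisor type $2$, with $c=2$ and $M=4$. Since $\sqrt5\in\Q(\phi)$, Theorem \ref{thm:general}(ii) shows that $\psi$ is normal in base $\phi$. The second assertion follows from (i), because $F_m\psi=\xi\phi^m+O(\phi^{-m})$.
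\end{proof}

The same $f$ shows that the sum of the reciprocals of the Pell numbers is normal in base $1+\sqrt2$. For the Lucas numbers the two cases in the definition of $f$ are interchanged. Taking $c=1$ shows that their reciprocal sum is normal in base $\phi$.

Section \ref{sec:regular} sets up a Poisson model for the primes in $(z,y]$ and proves Proposition \ref{prop:regular}. Section \ref{sec:count} derives Proposition \ref{prop:count} from an estimate for lacunary sums. Section \ref{sec:bad} combines the model with Proposition \ref{prop:count} to prove Proposition \ref{prop:bad}. Proposition \ref{prop:normal} is proved in section \ref{sec:normal}.

\section{Prime factors of consecutive integers--the proof of Proposition \ref{prop:regular}}\label{sec:regular}

We need a version of the Kubilius model \cite{Kub1964} for $k$ consecutive integers. As $k$ grows with $x$, we include a proof. In this section and in section \ref{sec:bad}, the index $h$ runs over the reduced classes modulo $M$. For an integer $N$ and $1\leq v\leq k$, let
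\[
X_{v,h}=\#\{z<p\leq y:\ p\mid N+v,\ p\equiv h\ (\mathrm{mod}\ M)\}.
\]
Let $\mu_h$ be the sum of $1/p$ over the primes $p\in(z,y]$ in the class $h$, so that $\sum_h\mu_h=\mu$.

\begin{lemma}[Poisson model]\label{lem:model}
Let $H\geq x$ be an integer, and let $N$ be uniform on $\{1,\ldots,H\}$. The joint law of $N\bmod W$ and the $X_{v,h}$ is within $o(1)$, in total variation, of the law under which all these variables are independent, $N\bmod W$ is uniform, and $X_{v,h}$ is Poisson with mean $\mu_h$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the set of pairs $(p,v)$ with $z<p\leq y$ and $1\leq v\leq k$, and let $\mathcal S=\{(p,v)\in\Pi:p\mid N+v\}$. Define $\mathcal S^*$ in the same way, with the residues $N\bmod p$ replaced by independent uniform residues. For $U\subseteq\Pi$ put
\[
g(U)=\Prob(U\subseteq\mathcal S^*)\leq\prod_{(p,v)\in U}\frac1p.
\]
For each class $\rho$ modulo $W$, the Chinese remainder theorem gives
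\[
\Prob(N\equiv\rho,\ U\subseteq\mathcal S)=g(U)/W+O(1/x).
\]

Let $\Lambda=k\mu$, and let $D$ be the least odd integer $\geq10\Lambda$. For $|U|\leq D$, apply the Bonferroni inequalities to $\mathcal S$ at depth $D$ and to $\mathcal S^*$ at depth $D+1$. With $U'$ running over subsets of $\Pi\setminus U$, we get
\begin{align*}
\Prob(N\equiv\rho,\ \mathcal S=U)&\geq\sum_{|U'|\leq D}(-1)^{|U'|}\Prob(N\equiv\rho,\ U\cup U'\subseteq\mathcal S)\\
&\geq\frac1W\Prob(\mathcal S^*=U)-\frac1W\sum_{|U'|=D+1}g(U\cup U')-O\Big(\frac{(2ky)^D}x\Big).
\end{align*}
Also $\Prob(|\mathcal S^*|>D)\leq\Lambda^{D+1}/(D+1)!$. Let $\rho^*$ be uniform modulo $W$ and independent of $\mathcal S^*$. Summing over $\rho$ and $U$, we find that the total variation distance between $(N\bmod W,\mathcal S)$ and $(\rho^*,\mathcal S^*)$ is
\[
\ll e^\Lambda\frac{\Lambda^{D+1}}{(D+1)!}+\frac{W(2ky)^{2D}}x.
\]
The first term is at most $e^\Lambda(e/10)^{10\Lambda}=o(1)$. The second is $x^{-1+o(1)}$, since $D\ll kL$ and $y^{2D}=x^{O(L/k)}$.

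For each $p$, the set $\{v:(p,v)\in\mathcal S^*\}$ is empty with probability $1-k/p$, and otherwise consists of one uniformly chosen element. Its indicator vector is therefore within $(k/p)^2$ in total variation of $k$ independent Poisson variables of mean $1/p$. These errors sum to at most $k^2/z=o(1)$. Adding the Poisson variables over the primes in each class $h$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
By \eqref{eq:sieve}, the blocks $J(b)$ with $b\leq x$ contain $O(\ell\lambda^{-1/10})$ marked integers on average. So (R1) fails for $o(x)$ of them. The same holds for (R2) by \eqref{eq:HR}.

For (R3) we use the fact that the primes outside $(z,y]$ usually move $t(n)$ by much less than $s$, once their mean effect is removed. Put
\[
t^\flat(n)=n-\kappa\big(\omega^\flat(n)+L-\mu\big).
\]
Call $n$ \emph{eligible} if $n=cr$ where $r$ has no prime factor $\leq2P$. Call $n$ \emph{exceptional} if $p^2\mid n$ for some $p>2P$, or if
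\[
\kappa\,\big|\omega(n)-\omega^\flat(n)-(L-\mu)\big|>s/4.
\]
By \eqref{eq:TK}, the number of exceptional $n\leq2x$ is
\begin{equation}\label{eq:exceptional}
\ll x/P+x\lambda/s^2\ll x\lambda^{-1/2}.
\end{equation}
An eligible $n$ that is not exceptional is marked, and satisfies
\begin{equation}\label{eq:tips}
|t(n)-t^\flat(n)|\leq s/4+O(1).
\end{equation}

Let $\mathcal N(m)$ be the set of eligible $n$ with
\[
|n-m-\kappa L|\leq\sqrt L,\qquad m-2s/3<t^\flat(n)\leq m-s/3.
\]
We apply Lemma \ref{lem:model} with $H=x$ and $N=m$. Whether $n=m+v$ is eligible depends only on $m\bmod W$. By \eqref{eq:sieve}, for every value of this residue there are $\gg\sqrt L/\log P$ eligible $m+v$ with $|v-\kappa L|\leq\sqrt L$. The condition on $t^\flat(m+v)$ asks that $\sum_hX_{v,h}$ lie in a given interval of length $s/(3\kappa)$ within distance $O(\sqrt\mu)$ of $\mu$. In the model these events are independent, and each has probability $\gg s/\sqrt L$ by Stirling's formula. Conditionally on the residue, $|\mathcal N(m)|$ thus has mean $\gg s/\log P\to\infty$, and its variance is at most its mean. Chebyshev's inequality and Lemma \ref{lem:model} give a constant $c_1>0$ such that
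\begin{equation}\label{eq:many}
|\mathcal N(m)|\geq c_1s/\log P
\end{equation}
for all but $o(x)$ integers $m\leq x$.

Each $n$ belongs to $\mathcal N(m)$ for at most $s$ values of $m$. By \eqref{eq:exceptional}, the number of $m\leq x$ for which \eqref{eq:many} holds and every element of $\mathcal N(m)$ is exceptional is $\ll x\lambda^{-1/2}\log P=o(x)$. In view of \eqref{eq:tips}, for all but $o(x)$ integers $m\leq x+\ell$ there is a marked $n\in(m,m+2\kappa L]$ with $m-s<t(n)\leq m$.

By Markov's inequality, all but $o(x)$ of the blocks contain at most $\epsilon\ell/2$ integers $m$ with no such $n$. For the other $m$ in a block, the integer $n$ lies in the same block unless $m$ is among its last $O(L)$ elements. This proves (R3) for all but $o(x)$ blocks.
\end{proof}

\section{Leading digits--the proof of Proposition \ref{prop:count}}\label{sec:count}

Put $\alpha=f(c)\gamma\neq0$. We need an exponential moment bound in which the coefficients are arbitrary.

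\begin{lemma}[Lacunary sums]\label{lem:lacunary}
There are constants $C\geq1$ and $\sigma_0>0$ such that, for $E\subseteq\{0,\ldots,s-1\}$, complex numbers $\zeta_j$ with $|\zeta_j|\leq1$, and $0\leq\sigma\leq\sigma_0$,
\[
\frac1{|I|}\sum_{Z\in I}\exp\Big(\sigma\re\sum_{j\in E}\zeta_je\big(\alpha\beta^{j+\{\kappa Z\}}\big)\Big)\leq C\exp(C\sigma^2|E|).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:count} assuming Lemma \ref{lem:lacunary}]
Given a vector with the two stated properties, list $\mathcal R$ as $n_1,\ldots,n_R$ so that the integers $t_i=n_i-\lfloor\kappa Z_{n_i}\rfloor$ are non-decreasing. From now on write $Z_i$ for $Z_{n_i}$. The sequences $(t_i)$ and $(Z_i)$ determine the vector, since $n_i=t_i+\lfloor\kappa Z_i\rfloor$. We have $|t_i|\leq\ell$ and $R=o(\ell)$, so the number of possible sequences $(t_i)$ is at most
\begin{equation}\label{eq:tipcount}
\binom{2\ell+R}{R}=e^{o(\ell)}.
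\end{equation}
We fix one of them and count the sequences $(Z_i)\in I^R$ that can accompany it.

Put $t_{R+1}=\infty$ and
\[
E_i=\{m\in\Z\cap[1,\ell]:t_i\leq m<\min(t_{i+1},t_i+s)\}.
\]
These sets are disjoint. By the first property they cover all but at most $\epsilon\ell$ integers of $[1,\ell]$. For any $(Z_i)\in I^R$ define
\[
u_i(m)=f(c)a^{Z_i}w_{t_i+\lfloor\kappa Z_i\rfloor-m}.
\]
If $m<t_i+s$ then the index of $w$ is positive, because $\kappa Z_i\gg L$. As $a=\beta^\kappa$, this gives
\begin{equation}\label{eq:u}
u_i(m)=\alpha\beta^{m-t_i+\{\kappa Z_i\}}\qquad(m<t_i+s).
\end{equation}
If $m\in E_i$ and $j>i$ then $m<t_j$. Hence
\[
\sum_i\sum_{m\in E_i}\sum_{j>i}|u_j(m)|\leq\sum_{j=1}^R\sum_{m<t_j}|\alpha|\beta^{m-t_j+1}\ll R.
\]
We may therefore drop these terms from the phase at a total cost $O(R)$. The second property then implies that
\begin{equation}\label{eq:large}
\Big|\sum_{i=1}^RU_i\Big|\geq\epsilon\ell,\qquad\text{where}\quad U_i=\sum_{m\in E_i}e\Big(B(m)+\sum_{j\leq i}u_j(m)\Big).
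\end{equation}

To count the sequences satisfying \eqref{eq:large}, let $Z_1,\ldots,Z_R$ be independent and uniform on $I$. The sum $U_i$ depends only on $Z_1,\ldots,Z_i$. By \eqref{eq:u} it has the form
\[
U_i=\sum_{j\in E_i-t_i}\zeta_je\big(\alpha\beta^{j+\{\kappa Z_i\}}\big),
\]
with unimodular $\zeta_j$ depending only on $Z_1,\ldots,Z_{i-1}$. We apply Lemma \ref{lem:lacunary} to $Z_R,Z_{R-1},\ldots,Z_1$ in turn. For $|\zeta|=1$ and $0\leq\sigma\leq\sigma_0$ this gives
\[
\E\exp\Big(\sigma\re\Big(\zeta\sum_iU_i\Big)\Big)\leq C^R\exp(C\sigma^2\ell).
\]
If \eqref{eq:large} holds, then $\re(\zeta\sum_iU_i)\geq\epsilon\ell/2$ for some fourth root of unity $\zeta$. Take $\sigma=\min(\sigma_0,\epsilon/(4C))$. Markov's inequality shows that \eqref{eq:large} has probability at most $4C^Re^{-\sigma\epsilon\ell/4}$. Together with \eqref{eq:tipcount}, this proves the proposition with $\eta=\sigma\epsilon/5$.
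\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lacunary}]
We use the classical method of Riesz products \cite[Chapter V]{Zyg1959}. Fix a positive integer $q$ with $\beta^q\geq3$, and put $\sigma_0=1/(2q)$. For $E'\subseteq E$ write
\[
G_{E'}(u)=\exp\Big(\sigma\re\sum_{j\in E'}\zeta_je(\alpha\beta^ju)\Big).
\]
The derivative of $t\mapsto G_E(\beta^t)$ on $[0,1]$ is $\ll e^s\beta^s=L^{o(1)}$. By Lemma \ref{lem:baker}, the average to be estimated equals
\[
\int_0^1G_E(\beta^t)\,dt+o(1)\ll1+\int_1^\beta G_E(u)\,du.
\]

Fix an integrable $\Phi\geq0$ such that $\Phi\geq1$ on $[1,\beta]$ and $\int_\R\Phi(u)e(tu)\,du=0$ for $|t|\geq|\alpha|/2$. A rescaled Fej\'er kernel has these properties. Let $E'$ be the part of $E$ in one residue class modulo $q$. Since $e^t\leq(1+t)e^{t^2}$ for $|t|\leq1/2$,
\[
G_{E'}(u)^q\leq e^{q^2\sigma^2|E'|}\prod_{j\in E'}\Big(1+q\sigma\re\big(\zeta_je(\alpha\beta^ju)\big)\Big).
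\]
Expand the product. Each term other than $1$ has a frequency $\alpha\sum\pm\beta^j$, the sum being over a non-empty subset of $E'$. This has absolute value at least $|\alpha|(1-\frac13-\frac19-\cdots)=|\alpha|/2$. It follows that
\[
\int_\R G_{E'}^q\,\Phi\leq e^{q^2\sigma^2|E'|}\int_\R\Phi.
\]
H\"older's inequality over the $q$ classes now gives $\int_\R G_E\Phi\leq e^{q\sigma^2|E|}\int_\R\Phi$, and the lemma follows.
\end{proof}

\section{Large prime factors--the proof of Proposition \ref{prop:bad}}\label{sec:bad}

Let $N$ be uniform on $\{1,\ldots,2Px\}$, and put
\[
\mathcal D=\Big\{d\in\Z:P<d\leq\Big(1+\frac1{2c}\Big)P\Big\}.
\]
Thus $\ell|\mathcal D|\asymp k$. For $d\in\mathcal D$ let $J_d=J(\lfloor N/d\rfloor)$. The $i$th element of $J_d$ is
\[
n(d,i)=\frac{N+v(d,i)}d,\qquad v(d,i)=di-d\{N/d\}\in[1,k].
\]
Let $V$ be the set of all $v(d,i)$ with $d\in\mathcal D$ and $1\leq i\leq\ell$. Every $d\in\mathcal D$ divides $W$, so the numbers $v(d,i)$ depend only on $N\bmod W$.

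\begin{lemma}[Marked integers are not shared]\label{lem:private}
If $n(d,i)$ is marked and $v(d,i)=v(d',i')$, then $(d,i)=(d',i')$.
\end{lemma}

\begin{proof}
Write $n(d,i)=cr$. Then $d'\mid cdr$, and $(d',r)=1$ because $d'\leq2P$. So $cd/d'$ is an integer. It differs from $c$ by $c|d-d'|/d'<1/2$. Hence $d=d'$, and then $i=i'$.
\end{proof}

For $v\in V$ let
\[
Y_{v,h}=\#\{p>y:\ p\mid N+v,\ p\equiv h\ (\mathrm{mod}\ M)\}.
\]
We call $N$ \emph{typical} if
\begin{itemize}
\item[(T1)] none of $N+1,\ldots,N+k$ is divisible by $p^z$ with $p\leq z$, or by $p^2$ with $p>z$,
\item[(T2)] $|V|\leq k\lambda^{-1/130}$,
\item[(T3)] $\sum_{v\in V}\sum_hY_{v,h}\leq k\lambda^2$.
\end{itemize}

\begin{lemma}[Most $N$ are typical]\label{lem:typical}
The integer $N$ is typical with probability $1-o(1)$.
\end{lemma}

\begin{proof}
For $1\leq v\leq k$, any positive integer $q$ divides $N+v$ with probability at most $2/q$. So (T1) fails with probability $\ll k(z2^{-z}+1/z)=o(1)$. If $v\in V$ then $N+v$ has a divisor in $(P,2P]$, so $\E|V|\ll k\lambda^{-1/120}$ by Lemma \ref{lem:table}. The sum in (T3) has mean at most $2k\sum_{y<p\leq4Px}1/p\ll k\lambda$. Markov's inequality now handles (T2) and (T3).
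\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bad}]
Let $\rho$ be a class modulo $W$ that contains a typical $N$. It determines $V$. Let $\mathcal Y(\rho)$ be the set of all arrays $Y=(Y_{v,h})$, $v\in V$, of non-negative integers with sum at most $k\lambda^2$. By (T2),
\begin{equation}\label{eq:entropy}
|\mathcal Y(\rho)|\leq\binom{\lfloor k\lambda^2\rfloor+M|V|}{M|V|}\leq\exp\big(O(k\lambda^{-1/130}\log\lambda)\big)=e^{o(k)}.
\end{equation}

We first check that, for typical $N$, the class $\rho$ and the arrays $X=(X_{v,h})$ and $Y$ decide which blocks $J_d$ are bad. Let $m(d,i)$ be the largest divisor of $n(d,i)$ composed of primes $\leq z$. By (T1) it is determined by $\rho$. Also by (T1), the cofactor $n(d,i)/m(d,i)$ is squarefree. It has $X_{v,h}+Y_{v,h}$ prime factors in the class $h$, where $v=v(d,i)$. Therefore (D1) gives
\begin{equation}\label{eq:fvalue}
f(n(d,i))=\tilde f\big(m(d,i),(X_{v,h}+Y_{v,h})_h\big)
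\end{equation}
for a fixed function $\tilde f$. By Dirichlet's theorem, $\tilde f$ is defined on all vectors of non-negative counts. The integer $n(d,i)$ is marked exactly when $m(d,i)$ is. In that case we call the pair $(d,i)$ marked, and the right side of \eqref{eq:fvalue} is $f(c)a^Z$ with
\begin{equation}\label{eq:Zvalue}
Z=Z(n(d,i))=\omega(m(d,i)/c)+\sum_hY_{v,h}+\sum_hX_{v,h}.
\end{equation}
Regularity of $J_d$ and the value of $S(J_d)$ depend only on the marked positions $i$ and on the numbers \eqref{eq:fvalue} and \eqref{eq:Zvalue}. The right sides of these formulas make sense for arbitrary arrays $X$ and $Y$. We use them to define the statement ``$d$ is bad for $(\rho,X,Y)$'', whether or not the triple comes from an integer $N$.

Fix $\delta>0$. Let $\mathcal E$ be the set of pairs $(\rho,X)$ such that $\rho$ contains a typical integer and, for some $Y\in\mathcal Y(\rho)$, at least $\delta|\mathcal D|$ elements of $\mathcal D$ are bad for $(\rho,X,Y)$. The definition of $\mathcal E$ does not involve the actual large prime factors of the $N+v$. We may thus estimate its probability in the model of Lemma \ref{lem:model}.

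In that model, condition on $\rho$ and fix $Y\in\mathcal Y(\rho)$. Condition further on the $X_{v,h}$ for all $v$ that do not come from a marked pair. By Lemma \ref{lem:private}, this fixes \eqref{eq:fvalue} for every unmarked pair, and distinct marked pairs have distinct $v$. The numbers \eqref{eq:Zvalue} are then independent translates of Poisson variables of mean $\mu$. Each takes any given value with probability $O(L^{-1/2})$. In particular, the events ``$d$ is bad'' are conditionally independent.

Suppose that $d$ has $R$ marked positions. If $R>\ell\lambda^{-1/20}$ then $d$ is not bad, by (R1). Otherwise we apply Proposition \ref{prop:count}, taking for $B$ the fixed contribution of the unmarked positions. The conditional probability that $d$ is bad is at most
\[
O(L^{-1/2})^R\,|I|^Re^{-\eta\ell}\leq O(\lambda)^Re^{-\eta\ell}\leq e^{-\eta\ell/2}.
\]
So at least $\delta|\mathcal D|$ values of $d$ are bad with probability at most $2^{|\mathcal D|}e^{-\eta\delta\ell|\mathcal D|/2}$. This bound is uniform in the variables we conditioned on. Summing over $Y$ with \eqref{eq:entropy}, we see that $\mathcal E$ has model probability at most
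\[
e^{o(k)}\,2^{|\mathcal D|}\,e^{-\eta\delta\ell|\mathcal D|/2}=o(1).
\]
By Lemma \ref{lem:model}, the pair $(\rho,X)$ attached to $N$ also lies in $\mathcal E$ with probability $o(1)$.

If $N$ is typical, then its own array $Y$ belongs to $\mathcal Y(\rho)$. Lemma \ref{lem:typical} therefore gives
\[
\frac1{|\mathcal D|}\sum_{d\in\mathcal D}\Prob(J_d\text{ is bad})\leq\delta+o(1).
\]
For $d\in\mathcal D$ and $1\leq b\leq x$ we have $\Prob(\lfloor N/d\rfloor=b)=d/(2Px)\geq1/(2x)$. Hence $J(b)$ is bad for at most $(2\delta+o(1))x$ such $b$. Since $\delta$ is arbitrary, the proposition follows.
\end{proof}

\section{Entropy--the proof of Proposition \ref{prop:normal}}\label{sec:normal}

\begin{proof}[Proof of Proposition \ref{prop:normal}]
Let $\xi'=\gamma'\xi>0$ with $\gamma'\in\Q(\beta)$. Dividing $\gamma'$ by a power of $\beta$ only shifts the digits, so we may assume $\xi'<1$. Write its greedy expansion as $\xi'=\sum_{j\geq1}\varepsilon_j\beta^{-j}$. Setting $\varepsilon_j=0$ for $j\leq0$ gives a point $\varepsilon$ of the $\beta$-shift $\Sigma$. Let $\mathsf T$ be the left shift on $\Sigma$.

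Choose a positive integer $q$ with $q\gamma'\in\Z[\beta]$, and let $g$ be the degree of $\beta$. Define $\pi:\Sigma\to(\R/\Z)^g$ by
\[
\pi(u)=\Big(\sum_{j\in\Z}\big(qu_j\beta^{i-j}\bmod1\big)\Big)_{0\leq i<g}.
\]
Since $\beta$ is a Pisot number, $\sum_{n\in\Z}\|\beta^n\|<\infty$. So the series converge uniformly and $\pi$ is continuous. We have $\pi\circ\mathsf T=A\circ\pi$, where $A$ is the toral endomorphism given by the companion matrix of the minimal polynomial of $\beta$. Its entropy with respect to Haar measure is $\log\beta$.

Now $\pi(\mathsf T^m\varepsilon)=(q\gamma'\xi\beta^{m+i})_{0\leq i<g}$. The numbers $1,\beta,\ldots,\beta^{g-1}$ are linearly independent over $\Q$, so (i) and Weyl's criterion show that this sequence is equidistributed in the torus. Let $\nu$ be any weak limit point of the averages of the point masses at $\mathsf T\varepsilon,\ldots,\mathsf T^x\varepsilon$. Then $\nu$ is invariant, and its image under $\pi$ is Haar measure. Entropy does not increase on passing to a factor, so $\nu$ has entropy at least $\log\beta$. By uniqueness of the measure of maximal entropy, $\nu$ is the Parry measure.

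The averages therefore converge to the Parry measure. Cylinder sets in $\Sigma$ are open and closed, so every finite word occurs in $\varepsilon$ with its Parry frequency.
\end{proof}

\end{document}
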